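\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}

\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\supp}{supp}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\red}{\rightsquigarrow}

\begin{document}
\title[Groups with the mixing property]{Alternating groups and classical groups with the mixing property for progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A family of finite groups has the \emph{mixing property} for progressions of length $k$ if, for random $x$ and $g$, any $k$ events determined respectively by $x,xg,\dots,xg^{k-1}$ are asymptotically independent. A question of Gowers and Tao asks whether quasirandom groups have this property. The answer is known to be positive for $k\le3$. We prove that the alternating groups $A_n$ have the mixing property for every $k$, with error $O(n^{-c})$. We also prove it for the classical groups of dimension $n\ge n_0(k)$ over $\F_q$, with error $O(\min\{q^{-c},e^{-cn}\})$. For each $k$, this answers the question for all nonabelian finite simple groups outside finitely many Lie types. In $A_n$ we show more generally that the two-sided translates of a $k$-tuple mix whenever its pairwise normalized Hamming distances are close to $1$. The proof uses diagonal embeddings of a fixed finite configuration into its finite powers.
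\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\E$ denotes the uniform average over a finite set, and a function is called \emph{bounded} if it takes values in $[-1,1]$. For a finite group $G$ and an integer $k\ge2$, put
\[
\Lambda_k(G)=\sup\ \E_{g\in G}\Bigl|\E_{x\in G}\prod_{j=0}^{k-1}f_j(xg^j)-\prod_{j=0}^{k-1}\E f_j\Bigr|,
\]
where the supremum is over all bounded functions $f_0,\dots,f_{k-1}$ on $G$. A family of groups has the \emph{mixing property} for progressions of length $k$ if $\Lambda_k(G)\to0$ as $|G|\to\infty$ in the family. In such a family, the number of progressions through $k$ given dense sets is determined asymptotically by the densities alone.

Abelian groups fail this property because of their characters. Gowers \cite{Gowers} called $G$ \emph{$D$-quasirandom} if all its nontrivial irreducible representations have degree at least $D$. A question raised in \cite{Gowers}, and formulated for general $k$ by Tao \cite{Tao}, asks whether $\Lambda_k(G)$ is small when $D$ is large. The work on this question includes the following results, some of which are stated with the absolute value outside $\E_g$:
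\begin{enumerate}
\item[(a)] Gowers \cite{Gowers}, for $k=2$ and all quasirandom groups;
\item[(b)] Tao \cite{Tao}, for $k=3$ and $\SL_n(q)$ with $n$ fixed, together with a partial result for $k=4$ and $\SL_2(q)$ in which $g$ is required to be diagonalizable over $\F_q$;
\item[(c)] Peluse \cite{Peluse}, for $k=3$ and the remaining nonabelian finite simple groups;
\item[(d)] Bhangale, Harsha and Roy \cite{BHR}, for $k=3$ and all quasirandom groups.
\end{enumerate}
As far as we know, no infinite family of groups had been shown to have the mixing property for any $k\ge4$.

Our purpose is to establish this property for progressions of every length. We show that for each $k$ there are $C,c,n_0>0$ such that
\[
\Lambda_k(A_n)\le Cn^{-c}\qquad\text{and}\qquad\Lambda_k(G)\le C\min\{q^{-c},e^{-cn}\}
\]
for every classical group $G$ of dimension $n\ge n_0$ over $\F_q$. The second bound includes the setting of \cite{Tao}, where $n$ is fixed and $q\to\infty$, once $n\ge n_0$. For each $k$, the question is thereby settled for all nonabelian finite simple groups outside finitely many Lie types. We do not settle it for Lie types of small rank, such as $\SL_2(q)$, or for general quasirandom groups.

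In $A_n$ the reason for mixing turns out to be metric. We prove that $xa_0y,\dots,xa_{k-1}y$ mix whenever the normalized Hamming distances between the $a_j$ are close to $1$, regardless of the relations that the $a_j$ satisfy. For comparison, Maurey's concentration inequality \cite{Maurey} puts a translate of $(a_j)$ \emph{near} any dense set. Our theorem puts two-sided translates \emph{inside} the set, and counts them.

One step of the proof has a parallel in the theory of L\'evy groups. Dai, Gao and Ya\~nez \cite{DGY}, building on Pestov \cite{Pestov}, prove the L\'evy property of isometry groups of Urysohn spaces by embedding a finite group $\Gamma$, with its action, diagonally into a high power $\Gamma^m$. This preserves the given configuration while providing $m$ independent coordinates, on which measure concentrates. We use a similar embedding for configurations of permutations. We locate a power $\Gamma^m$ inside $G$, where $\Gamma$ is an alternating group depending only on $k$, and we replace the progression by the diagonal image of a fixed configuration in $\Gamma$. Concentration then turns a qualitative fact about generation in $\Gamma\times\Gamma$ into an estimate, which exchanges this configuration for another one on a positive proportion of the coordinates. After boundedly many exchanges two points remain, and character theory applies. The new ingredient that makes the configuration shrink is to split a suitable parallelogram into its two diagonals, rather than into two parallel sides.

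Section~\ref{sec:known} collects the results that we quote. Section~\ref{sec:powers} develops the argument on finite powers. Alternating groups are treated in Section~\ref{sec:alt} and classical groups in Section~\ref{sec:classical}. Section~\ref{sec:final} records some consequences.

\section{A Review of Known Results}\label{sec:known}

Fix $k\ge2$. We write $A\ll B$ or $A=O(B)$ if $|A|\le CB$. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $k$ and may change from line to line. All $L^2$ norms refer to uniform probability measures.

\subsection{Character bounds}
For $b\in G$, let
\[
T_bf(z)=\E_{y\in G}f(zy^{-1}by),\qquad \rho_G(b)=\max_{\chi\ne1}\frac{|\chi(b)|}{\chi(1)},
\]
where $\chi$ ranges over irreducible characters. The operator $T_b$ multiplies the matrix coefficients of $\chi$ by $\chi(b)/\chi(1)$. Hence $\|T_bf-\E f\|_2\le\rho_G(b)\|f\|_2$.

For a partition $\lambda$ of $n$, let $r_\lambda=\chi_\lambda/\chi_\lambda(1)$ be the normalized character of $S_n$, and let $\lambda'$ be the conjugate partition. The support of a permutation is the set of points that it moves.

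\begin{theorem}[Roichman \cite{Roichman}]\label{thm:roichman}
There are absolute constants $c_0>0$ and $0<c_1<1$ such that, for $n>4$ and $b\in S_n$,
\[
|r_\lambda(b)|\le\max\{c_1,\lambda_1/n,\lambda_1'/n\}^{c_0|\supp b|}.
\]
\end{theorem}

A \emph{classical group of dimension $n$ over $\F_q$} is one of $\SL_n(q)$, $\mathrm{SU}_n(q)$, $\mathrm{Sp}_n(q)$, $\Omega_n^{\pm}(q)$ with $n$ even, or $\Omega_n(q)$ with $nq$ odd. For $b$ in such a group, let $\operatorname{s}(b)$ be the codimension of its largest eigenspace over the algebraic closure.

\begin{theorem}\label{thm:chars}
Let $G$ be a classical group of dimension $n\ge8$ over $\F_q$. The following hold with absolute constants.
\begin{enumerate}
\item[(i)] \textup{(Gluck \cite{Gluck})} If $b\in G$ is not central, then $\rho_G(b)\le Cq^{-1/2}$.
\item[(ii)] \textup{(Larsen--Tiep \cite{LT})} For all $b\in G$ and irreducible $\chi$, we have $|\chi(b)|/\chi(1)\le\chi(1)^{-c\operatorname{s}(b)/n}$.
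\item[(iii)] \textup{(Landazuri--Seitz \cite{LS})} For irreducible $\chi\ne1$, we have $\chi(1)\ge\max\{(q-1)/2,e^{cn}\}$.
\end{enumerate}
\end{theorem}

\subsection{Three counting tools}
The first tool is the box inequality, which consists of $k$ applications of Cauchy--Schwarz (see \cite{GowersBox}). The form below is obtained by applying it to $(h_j)\mapsto F(h_0\cdots h_{k-1}z)$ and averaging over $z$.

\begin{lemma}\label{lem:box}
Let finite groups $E_0,\dots,E_{k-1}$ act on a finite set by commuting actions. Let $F,F_0,\dots,F_{k-1}$ be bounded functions on this set, with $F_j$ invariant under $E_j$. Then
\[
\Bigl|\E\,F\prod_jF_j\Bigr|^{2^k}\le\E_z\,\E_{h_j\in E_j}\prod_{\omega\in\{0,1\}^k}F(h_0^{\omega_0}\cdots h_{k-1}^{\omega_{k-1}}z).
\]
\end{lemma}

The second is concentration of measure on a finite power, in Hoeffding's form \cite{Hoeffding}. If $m$ independent events each have probability at least $p$, then fewer than $pm/2$ of them occur with probability at most $e^{-p^2m/2}$.

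The third is Warning's theorem \cite{Warning}. If polynomial equations over $\F_q$ in $d$ variables have a common solution and their degrees sum to at most $D$, then they have at least $q^{d-D}$ common solutions.

\subsection{Related methods}
Tensorizing a spectral gap in order to smooth the functions in a correlation, and then interpolating between distributions, is a strategy of Mossel \cite{Mossel} for product spaces. Bhangale, Khot, Liu and Minzer \cite{BKLM} proved an inverse theorem for powers of arbitrary distributions without abelian embeddings. It is the closest relative of Section~\ref{sec:powers} that we know, although we do not use it. Lemma~\ref{lem:gradient}(i) is the usual reverse Poincar\'e inequality \cite{BGL}. Lemma~\ref{lem:angle} combines quasirandomness with the Lang--Weil estimates \cite{LW}, a combination also used in \cite{Tao}.

\section{Correlations on Finite Powers}\label{sec:powers}

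In this section we bound a correlation of $k$ functions by a correlation of two. For a finite set $X$, we write $\SL(X)$ for the special linear group of $\F_q^X$.

\begin{definition}
Let $a_0=1,a_1,\dots,a_{k-1}\in G$. Let $S$ be a set of size $N$ and let $\Omega=S\times\{0,\dots,k-1\}$. Call $S\times\{j\}$ the \emph{level} $j$. For $h\in\Alt(S)$, let $h^{(j)}$ act as $h$ on level $j$ and trivially on the other levels. A \emph{tower of width $N$} for $(a_j)$ is an embedding of $\Alt(\Omega)$ into $G$ under which
\[
a_jh^{(0)}a_j^{-1}=h^{(j)}\qquad\text{for all $h$ and $j$.}
\]
A \emph{linear tower} is defined in the same way, with $\SL$ in place of $\Alt$.
\end{definition}

A linear tower restricts to a tower by means of permutation matrices. Both kinds restrict to any smaller width.

\begin{theorem}\label{thm:tower}
Suppose that $(a_j)$ has a tower of width $N$ in a finite group $G$. Then for all bounded $w,f_0,\dots,f_{k-1}$,
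\[
\Bigl|\E_{x,y\in G}\,w(y)\prod_jf_j(xa_jy)\Bigr|\ll\Bigl(e^{-cN}+\max_b\|T_bf_0\|_2\Bigr)^c,
\]
where $b$ ranges over the elements of $\Alt(\Omega)$ having at least $cN$ cycles of a common length greater than $1$.
\end{theorem}

The proof occupies the next three subsections. A supremum over the empty set is taken to be $0$.

\subsection{From towers to cubes}
For pairwise commuting $s_1,\dots,s_d$, the \emph{cube} $[s_1,\dots,s_d]$ is the indexed family $(s_1^{\omega_1}\cdots s_d^{\omega_d})_{\omega\in\{0,1\}^d}$. We call the $s_i$ its \emph{directions}. Their order is immaterial, and $[Q,s]$ denotes the cube $Q$ with the direction $s$ added. For a cube $Q$ in $G$, put
\[
U_f(Q)=\E_{x,y\in G}\prod_{p\in Q}f(xpy).
\]

\begin{lemma}\label{lem:cube}
Given a tower \textup{(}or a linear tower\textup{)} for $(a_j)$, let $E_0,\dots,E_{k-1}$ be pairwise commuting subgroups of $\Alt(S)$ \textup{(}or of $\SL(S)$\textup{)}. Then for bounded $w$ and $f_j$,
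\[
\Bigl|\E_{x,y}\,w(y)\prod_jf_j(xa_jy)\Bigr|^{2^k}\le\E_{h_j\in E_j}U_{f_0}([s_0,\dots,s_{k-1}]),
\]
where $s_0=h_0^{(0)}$ and $s_j=h_j^{(0)}(h_j^{(j)})^{-1}$ for $j\ge1$.
\end{lemma}

\begin{proof}
Let $h\in E_0$ act on $G\times G$ by $(x,y)\mapsto(x(h^{(0)})^{-1},y)$. For $j\ge1$, let $h\in E_j$ act by $(x,y)\mapsto(x(h^{(j)})^{-1},h^{(0)}y)$. These actions commute. The function $w(y)$ is $E_0$-invariant, and $f_j(xa_jy)$ is $E_j$-invariant for $j\ge1$. Apply Lemma~\ref{lem:box} to $F(x,y)=f_0(xy)$, and replace $h_0$ by its inverse.
\end{proof}

\subsection{Diagonal copies of a pattern}
Let $G$ be any finite group containing $\Alt(\Omega)$.

\begin{definition}
A \emph{pattern} on a finite set $Y$ is a finite family $\sigma=(\sigma_i)_{i\in I}$ in $\Alt(Y)$, repetitions allowed, with a distinguished index $0$ such that $\sigma_0=1$. A family $(b_i)_{i\in I}$ in $\Alt(\Omega)$ with $b_0=1$ \emph{contains $m$ copies of $\sigma$} if some subset of $\Omega$ can be identified with $Y\times\{1,\dots,m\}$ so that each $b_i$ acts on it as the diagonal element $(\sigma_i,\dots,\sigma_i)$ of $\Alt(Y)^m$.
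\end{definition}

For bounded $f$ on $G$ and real $m\ge0$, define
\[
\|f\|_{\sigma,m}=\sup\Bigl|\E_{x,y\in G}\,f(xy)\prod_{i\ne0}f_i(xb_iy)\Bigr|.
\]
The supremum is over all bounded $f_i$ and all $(b_i)$ containing at least $m$ copies of $\sigma$. We write $\sigma\red\tau$ if there are $C,c>0$, depending only on the two patterns, such that
\[
\|f\|_{\sigma,m}\le C\bigl(\|f\|_{\tau,cm}+e^{-cm}\bigr)^c
\]
for all $G$, $\Omega$, $f$ and $m$. This relation is transitive.

The group $\Alt(Y)^2$ acts on $\Alt(Y)$ by $(u,v)\cdot z=uzv^{-1}$. For a finite group $H$, let $\pi_H$ be the uniform measure on $H$, regarded as a projection in the group algebra. The next lemma is where the finite power is used.

\begin{lemma}\label{lem:exchange}
Split a pattern $\sigma$ into two subfamilies $\sigma'$ and $\sigma''$, with the distinguished entry in $\sigma'$. Let $H_0,H_1\le\Alt(Y)^2$ fix every entry of $\sigma'$ and of $\sigma''$, respectively. Then $\sigma\red(\sigma',h\cdot\sigma')$ for every $h\in H=\langle H_0,H_1\rangle$.
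\end{lemma}

\begin{proof}
In the regular representation of $H$, the operator $\pi_{H_0}\pi_{H_1}\pi_{H_0}$ is a positive contraction whose fixed vectors are exactly the $H$-invariant vectors. So there is $0<\delta\le1$ such that, as operators,
\[
0\le\pi_{H_0}\pi_{H_1}\pi_{H_0}\le(1-\delta)+\delta\pi_H\le(1-\delta)+\tfrac\delta4(2+h+h^{-1})=:\nu.
\]
Here $\nu$ is a probability measure on $H$ with $\nu(h)\ge\delta/4$. Inequalities between positive operators pass to tensor powers. Hence, in every unitary representation of $H^m$,
\begin{equation}\label{eq:tensor}
\pi_{H_0^m}\pi_{H_1^m}\pi_{H_0^m}\le\nu^{\otimes m}.
\end{equation}

Suppose that $(b_i)$ contains $m$ copies of $\sigma$, so that $\Alt(Y)^m\le G$. Then $(u,v)\in H^m$ acts on $L^2(G\times G)$ by sending $F(x,y)$ to $F(xu,v^{-1}y)$. Put $f_0=f$. Let $F'$ and $F''$ be the products of the functions $f_i(xb_iy)$ over the indices of $\sigma'$ and of $\sigma''$. They are invariant under $H_0^m$ and $H_1^m$, respectively. By \eqref{eq:tensor},
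\[
|\langle F',F''\rangle|^2\le\|\pi_{H_1^m}F'\|_2^2\le\int\E_{x,y}F'(x,y)F'(xu,v^{-1}y)\,d\nu^{\otimes m}(u,v).
\]
The integrand is a correlation for the family consisting of the $b_i$ and the $ub_iv^{-1}$, where $i$ runs over the indices of $\sigma'$. This family has a copy of $\tau=(\sigma',h\cdot\sigma')$ at every coordinate where $(u,v)$ equals $h$. By concentration, there are at least $\delta m/8$ such coordinates outside an event of probability at most $e^{-\delta^2m/32}$. Therefore
\[
\|f\|_{\sigma,m}^2\le\|f\|_{\tau,\delta m/8}+e^{-\delta^2m/32}.\qedhere
\]
\end{proof}

For an element $s$ and a subgroup $Z$, let $K(s,Z)$ be the group generated by the commutators $svs^{-1}v^{-1}$ with $v\in Z$. It is normalized by $Z$.

\begin{corollary}\label{cor:replace}
Let $[Q,s]$ be a cube in $\Alt(Y)$, and let $Z\le\Alt(Y)$ centralize $Q$. Then $[Q,s]\red[Q,s']$ for every $s'\in K(s,Z)$.
\end{corollary}

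\begin{proof}
For $v\in Z$, the pair $(v,v)$ fixes the entries of $Q$, and $(svs^{-1},v)$ fixes those of $sQ$. The group generated by these pairs contains $(s',1)$.
\end{proof}

\subsection{A parallelogram with skew diagonals}\label{sub:skew}
Let $X_1,X_2$ be nonempty sets whose sizes are divisible by $8$, and let $X=X_1\times X_2$. Write $X_1=\Z/4\times R_1$, so that $X=\Z/4\times R$ with $R=R_1\times X_2$. Then $16$ divides $|R|$. We regard permutations of a factor as permutations of $X$.

Let $\alpha\in\Alt(X_1)$ add $1$ to the coordinate in $\Z/4$, and let $\gamma'\in\Alt(R)$ be an involution without fixed points. They generate a copy of $\Z/4\times\Z/2$ acting freely on $X$. Put
\[
\beta=\alpha\gamma',\qquad\gamma=\alpha\beta=\alpha^2\gamma'.
\]
The parallelogram $[\alpha,\beta]$ has diagonals $(1,\gamma)$ and $(\alpha,\beta)$.

Let $D(\gamma)$ be the commutator subgroup of the centralizer of $\gamma$ in $\Sym(X)$. It consists of the even permutations that commute with $\gamma$ and permute its $2$-cycles evenly. Define $D(\gamma')$ likewise, and put
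\begin{equation}\label{eq:H}
H_0=\{(v,v):v\in D(\gamma)\},\qquad H_1=\{(\alpha v\alpha^{-1},v):v\in D(\gamma')\}.
\end{equation}
Then $H_0$ fixes $1$ and $\gamma$, while $H_1$ fixes $\alpha$ and $\beta$.

\begin{lemma}\label{lem:generate}
The groups $D(\gamma)$ and $D(\gamma')$ generate $\Alt(X)$. The groups $H_0$ and $H_1$ generate $\Alt(X)^2$.
\end{lemma}

\begin{proof}
Let $M=\langle D(\gamma),D(\gamma')\rangle$. This group is transitive. The stabilizer of $p\in X$ has an orbit containing $X\setminus\{p,\gamma p\}$ and an orbit containing $X\setminus\{p,\gamma'p\}$. As $\gamma p\ne\gamma'p$, the group $M$ is $2$-transitive. It contains $(p\ \gamma p)(p_1\ \gamma p_1)$ and $(p\ \gamma'p)(p_2\ \gamma'p_2)$, where $p_1,p_2$ are chosen so that the two supports meet only in $p$. Their commutator is a $3$-cycle. By Jordan's theorem, $M=\Alt(X)$.

Since $\alpha$ normalizes $D(\gamma')$, the group $H=\langle H_0,H_1\rangle$ projects onto both factors. By simplicity, it remains to find a nontrivial element $(u,1)\in H$. As $\alpha\notin\langle\gamma,\gamma'\rangle$, there is a union $O$ of two orbits of $\langle\gamma,\gamma'\rangle$ with $\alpha O\ne O$. Let $v$ agree with $\gamma'$ on $O$ and with the identity elsewhere. Then $v\in D(\gamma)\cap D(\gamma')$, and we can take $u=\alpha v\alpha^{-1}v^{-1}\ne1$.
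\end{proof}

This allows us to merge two directions of a cube into one.

\begin{lemma}\label{lem:merge}
Suppose that $\Alt(X)$ is embedded in $\Alt(Y)$ and centralizes a cube $Q$. If $s\in\Alt(X_1)$ and $t\in\Alt(X_2)$ are nontrivial, then $[Q,s,t]\red[Q,z]$ for some nontrivial $z\in\Alt(X)$.
\end{lemma}

\begin{proof}
Step 1: Corollary~\ref{cor:replace}, applied to the simple group $\Alt(X_1)$, gives $[Q,s,t]\red[Q,\alpha,t]$.

Step 2: Let $B\le(\Z/4)^R$ consist of the vectors with sum zero. The group $Z=B\rtimes\Alt(R)\le\Alt(X)$ centralizes $\alpha$. The normal subgroup $K(t,Z)$ of $Z$ contains $\Alt(R)$, because $t$ is a nontrivial element of this simple group. It therefore contains $(e_i-e_l)-(e_j-e_l)$ for distinct $i,j,l\in R$, where the $e_i$ are the standard basis vectors. So $K(t,Z)=Z$. Since $4$ divides $|R|$, we have $\alpha\in B$ and $\beta\in Z$. Thus $[Q,\alpha,t]\red[Q,\alpha,\beta]$.

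Step 3: Split $[Q,\alpha,\beta]$ into $(Q,\gamma Q)$ and $(\alpha Q,\beta Q)$. Choose $v\in\Alt(X)$ with $v\gamma v^{-1}=\gamma'$. The pair $h=(\gamma v\gamma,v)$ sends $1$ to $\gamma\gamma'$ and fixes $\gamma$. By Lemmas~\ref{lem:exchange} and~\ref{lem:generate},
\[
[Q,\alpha,\beta]\red(Q,\gamma Q,\gamma\gamma'Q,\gamma Q).
\]

Step 4: Split the last pattern into $Q$ and the remaining entries. By Lemma~\ref{lem:generate}, some $u\in D(\gamma')$ does not commute with $\gamma$. The pair $(u,u)$ fixes the entries of $Q$, and $(\gamma u\gamma^{-1},u)$ fixes the remaining ones. Apply Lemma~\ref{lem:exchange} with $h=(z,1)$, where $z=\gamma u\gamma^{-1}u^{-1}\ne1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Let $P=P_0\times\dots\times P_{k-1}$ with $|P_j|=8$, and fix involutions $\iota_j\in\Alt(P_j)$. Let $m=\lfloor N/8^k\rfloor$, which we may assume is positive. Identify $P\times\{1,\dots,m\}$ with a subset of $S$, and apply Lemma~\ref{lem:cube} with $E_j=\langle\iota_j\rangle^m$.

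Put $Y=P\times\{0,\dots,k-1\}$. Let $\kappa_j\in\Alt(Y)$ act as $\iota_j$ on the levels in $\{0,j\}$ and trivially elsewhere, and let $\kappa=[\kappa_0,\dots,\kappa_{k-1}]$. At each of the $m$ coordinates, independently and with probability $2^{-k}$, all the $h_j$ are nontrivial. Each such coordinate gives a copy of $\kappa$ in $[s_0,\dots,s_{k-1}]$. By concentration,
\[
\Bigl|\E_{x,y}\,w(y)\prod_jf_j(xa_jy)\Bigr|^{2^k}\le\|f_0\|_{\kappa,cm}+e^{-cm}.
\]

Now let $\Alt(P)$ act on level $0$ of $Y$ only. Its subgroup $\Alt(P_j)$ centralizes $\kappa_i$ and $\Alt(P_i)$ for $i\ne j$, and $K(\kappa_j,\Alt(P_j))=\Alt(P_j)$. Applying Corollary~\ref{cor:replace} to each direction in turn gives $\kappa\red[\iota_0,\dots,\iota_{k-1}]$. Next, $k-1$ applications of Lemma~\ref{lem:merge} merge the factors of $P$ one at a time. Hence $\kappa\red[z]=(1,z)$ for some nontrivial $z\in\Alt(P)$. All the patterns in this chain depend only on $k$.

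Finally, for bounded $f$ we have
\[
|\E_{x,y}f_0(xy)f(xby)|=|\langle f,T_{b^{-1}}f_0\rangle|\le\|T_{b^{-1}}f_0\|_2.
\]
If $(1,b)$ contains at least $cN$ copies of $(1,z)$, then $b^{-1}$ has at least $cN$ cycles of a common length greater than $1$.
\end{proof}

\section{The Mixing Property of Alternating Groups}\label{sec:alt}

In this section $G=A_n$, equipped with the normalized Hamming metric $d(a,b)=|\{i:a(i)\ne b(i)\}|/n$.

\begin{theorem}\label{thm:hamming}
Let $a_0,\dots,a_{k-1}\in A_n$ satisfy $d(a_i,a_j)\ge1-\varepsilon$ for $i\ne j$. Then for all bounded $f_0,\dots,f_{k-1}$,
\[
\E_y\Bigl|\E_x\prod_jf_j(xa_jy)-\prod_j\E f_j\Bigr|\ll(\varepsilon+1/n)^c.
\]
\end{theorem}

\begin{corollary}\label{cor:alt}
For every $k$ we have $\Lambda_k(A_n)\ll n^{-c}$.
\end{corollary}

\begin{proof}
In any finite group, replacing $g$ by $y^{-1}gy$ and $x$ by $xy$ gives
\begin{equation}\label{eq:conj}
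\E_g\Bigl|\E_x\prod_jf_j(xg^j)-\prod_j\E f_j\Bigr|=\E_{g,y}\Bigl|\E_x\prod_jf_j(xg^jy)-\prod_j\E f_j\Bigr|.
\end{equation}
For $1\le l<k$, the expected number of fixed points of $g^l$ is at most $l$ in $S_n$, and hence at most $2l$ in $A_n$. Apply Theorem~\ref{thm:hamming} to $a_j=g^j$, and use Jensen's inequality.
\end{proof}

We turn to the proof of Theorem~\ref{thm:hamming}. Put $\eta=\varepsilon+1/n$. We may assume that $\eta$ is small in terms of $k$, so that $n$ is large. Multiplying all the $a_j$ on the left by one element changes neither the distances nor the averages. Thus any one of the $a_j$ can be normalized to be $1$.

\subsection{Smoothing the functions}
Let $\Theta$ be the conjugacy class of products of two disjoint transpositions. For $\theta\in\Theta$ put $\partial_\theta f(z)=f(z\theta)-f(z)$, and let
\[
L=n\,\E_{\theta\in\Theta}\partial_\theta,\qquad P_t=e^{tL}.
\]
The operator $P_t$ is convolution with a conjugation-invariant probability measure. It preserves means and boundedness, and it commutes with every $\partial_\theta$.

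The space $L^2(A_n)$ is the orthogonal sum, over partitions $\lambda$ up to conjugation, of the spaces of matrix coefficients of $\chi_\lambda$ restricted to $A_n$. On the summand $\lambda$, the operator $-L$ is the scalar $\mu_\lambda=n(1-r_\lambda(\theta))$. Put $d_\lambda=n-\max\{\lambda_1,\lambda'_1\}$. Theorem~\ref{thm:roichman} gives
\begin{equation}\label{eq:ratio}
|r_\lambda(b)|\le\exp(-c\,d_\lambda|\supp b|/n).
\end{equation}
On every nonconstant summand we have
\begin{equation}\label{eq:eigen}
c\le\mu_\lambda\le8d_\lambda.
\end{equation}
The lower bound follows from \eqref{eq:ratio}. For the upper bound, note that $\lambda$ or $\lambda'$ occurs in the permutation module on $d_\lambda$-tuples of distinct points. A random $\theta$ fixes a given tuple with probability at least $1-4d_\lambda/n$. So all eigenvalues of the resulting Markov chain are at least $1-8d_\lambda/n$.

\begin{lemma}\label{lem:smooth}
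For $1/n\le t\le1$,
\[
\E_{x,y}\prod_jf_j(xa_jy)=\E_{x,y}\prod_j(P_tf_j)(xa_jy)+O(t^c).
\]
\end{lemma}

\begin{proof}
We replace the functions one at a time. After relabeling, it suffices to bound a correlation in which $a_0=1$, the first function is $f=(f_0-P_tf_0)/2$, and the other functions are bounded.

At least $n/2$ points $p$ have pairwise distinct images $a_j(p)$. Choosing among these greedily, we find a set $S$ of size at least $n/(2k^2)$ such that $(p,j)\mapsto a_j(p)$ is injective on $S\times\{0,\dots,k-1\}$. This gives a tower of width $|S|$.

Let $b$ be as in Theorem~\ref{thm:tower}. It moves at least $cn$ points. It has two cycles of equal length, so its conjugacy classes in $A_n$ and $S_n$ coincide. By \eqref{eq:ratio} and \eqref{eq:eigen},
\[
\|T_bf\|_2\le\max_\lambda|r_\lambda(b)|(1-e^{-t\mu_\lambda})\le\max_\lambda8t\,d_\lambda e^{-cd_\lambda}\ll t.
\]
Theorem~\ref{thm:tower} now gives the lemma.
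\end{proof}

\begin{lemma}\label{lem:gradient}
Let $f$ be bounded, let $t>0$ and let $F=P_tf$. Let $a\in A_n$ and $\theta\in\Theta$. The norms below are taken over $(x,y)\in A_n^2$.
\begin{enumerate}
\item[(i)] For every $z$, we have $\E_{\theta'\in\Theta}(\partial_{\theta'}F(z))^2\le1/(tn)$.
\item[(ii)] $\|F(xa\theta y)-F(xay)\|_2^2\ll e^{-ct}/(tn)$.
\item[(iii)] If $h$ is a product of at most four members of $\Theta$, each with support disjoint from that of $\theta$, then
\[
\|F(xah\theta y)-F(xahy)-F(xa\theta y)+F(xay)\|_2\ll1/(tn).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Jensen's inequality,
\[
\frac{d}{ds}P_s\bigl((P_{t-s}f)^2\bigr)=nP_s\bigl(\E_{\theta'}(\partial_{\theta'}P_{t-s}f)^2\bigr)\ge n\,\E_{\theta'}(\partial_{\theta'}F)^2.
\]
Integrating over $[0,t]$ gives (i).

The elements $xay$ and $y^{-1}\theta y$ are independent and uniform in $A_n$ and $\Theta$. Also $\E_{\theta'}\partial_{\theta'}^*\partial_{\theta'}=-2L/n$. So the left side of (ii) is at most $\max_\lambda(2\mu_\lambda/n)e^{-2t\mu_\lambda}$, and (ii) follows from \eqref{eq:eigen}.

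In (iii) we may assume by telescoping that $h\in\Theta$. The conjugate of $(\theta,h)$ by $y$ is then uniform among the pairs with disjoint supports. These make up at least half of $\Theta^2$. Hence the squared norm is at most
\[
2\,\E_{\theta',\theta''}\|\partial_{\theta'}\partial_{\theta''}F\|_2^2\le2\max_\lambda(2\mu_\lambda/n)^2e^{-2t\mu_\lambda}\ll(tn)^{-2}.\qedhere
\]
\end{proof}

\subsection{Mixing of smooth functions}

\begin{proposition}\label{prop:smoothmix}
For $0<t\le1$,
\[
\E_{x,y}\prod_j(P_tf_j)(xa_jy)=\prod_j\E f_j+O(\eta^{1/2}/t).
\]
\end{proposition}

\begin{proof}
Normalize $a_0=1$. Put $F_j=P_tf_j$, $\varphi_j(x,y)=F_j(xa_jy)$ and $\Phi=\prod_{j\ge1}\varphi_j$. By induction on the number of functions, it suffices to show that
\begin{equation}\label{eq:decouple}
\E_{x,y}f(xy)\Phi(x,y)=\E f\cdot\E\Phi+O(\eta^{1/2}/t)
\end{equation}
for every bounded $f$. For $\theta\in\Theta$, let $\ell_\theta$ and $r_\theta$ be the commuting self-adjoint involutions of $L^2(A_n^2)$ given by the substitutions $x\mapsto x\theta$ and $y\mapsto\theta y$. Put $\nabla_\theta=(\ell_\theta-1)(r_\theta-1)$.

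\begin{claim}\label{claim:second}
$\E_\theta\|\nabla_\theta\Phi\|_2^2\ll\eta/(t^2n)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:second}]
Let $V=\supp\theta$. Call $\theta$ \emph{good} if $V\cap a_iV=\varnothing$ for all $i\ge1$. Each of these $a_i$ has at most $\varepsilon n$ fixed points, so all but an $O(\eta)$ proportion of the $\theta$ are good. For every $\theta$, Lemma~\ref{lem:gradient}(ii) gives
\[
\|\nabla_\theta\Phi\|_2\le2\|(r_\theta-1)\Phi\|_2\ll(tn)^{-1/2}.
\]
It is therefore enough to prove that $\|\nabla_\theta\Phi\|_2\ll1/(tn)$ for good $\theta$.

Put $u_i=(\ell_\theta-1)\varphi_i$, $v_i=(r_\theta-1)\varphi_i$ and $w_i=\nabla_\theta\varphi_i$. Then
\[
\nabla_\theta\Phi=\prod_i(\varphi_i+u_i+v_i+w_i)-\prod_i(\varphi_i+u_i)-\prod_i(\varphi_i+v_i)+\prod_i\varphi_i.
\]
Expanding, we obtain the pointwise bound
\[
|\nabla_\theta\Phi|\ll\sum_i|w_i|+\sum_{i\ne j}|u_iv_j|.
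\]
Let $\theta_i=a_i^{-1}\theta a_i$, so that $\ell_\theta\varphi_i=F_i(xa_i\theta_iy)$. The supports of $\theta_i$ and $\theta$ are disjoint. Hence $\|w_i\|_2\ll1/(tn)$ by Lemma~\ref{lem:gradient}(iii).

To bound $u_iv_j$, we move the difference in $v_j$ to an independent position. Call $\theta'\in\Theta$ \emph{admissible} if its support $V'$ satisfies $V\cap a_lV'=\varnothing$ for all $l\ge0$. At least half of the $\theta'$ are admissible. For such a $\theta'$, let $h$ be a product of four disjoint transpositions that exchanges $V$ with $V'$ and satisfies $h\theta h=\theta'$. Consider the measure-preserving substitution
\[
(x,y)\mapsto(xa_jha_j^{-1},hy).
\]
It turns $v_j$ into $v_j'=F_j(xa_j\theta'y)-F_j(xa_jy)$. It turns $u_i$ into
\[
u_i'=F_i(xa_ih'\theta_ihy)-F_i(xa_ih'hy),\qquad h'=a_i^{-1}a_jha_j^{-1}a_i.
\]
The set $V$ misses both $a_i(V\cup V')$ and $a_j(V\cup V')$. So the supports of $h$ and $h'$ are disjoint from $\supp\theta_i=a_i^{-1}V$. Lemma~\ref{lem:gradient}(iii), applied to $h'h$, gives $\|u_i'-u_i\|_2\ll1/(tn)$. Therefore
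\[
\|u_iv_j\|_2^2=\|u_i'v_j'\|_2^2\ll\|u_iv_j'\|_2^2+(tn)^{-2}.
\]
Average this over admissible $\theta'$. By Lemma~\ref{lem:gradient}(i), the average of $(v_j')^2$ is at most $2/(tn)$ at every point. Since $\|u_i\|_2^2\ll1/(tn)$, we get $\|u_iv_j\|_2\ll1/(tn)$.
\end{proof}

Let $\Psi(s)=\E_{x,y}(P_sf)(xy)\Phi(x,y)$. Then $\Psi'(s)=n\,\E_\theta\langle J_\theta,\Phi\rangle$, where
\[
J_\theta(x,y)=(P_sf)(x\theta y)-(P_sf)(xy).
\]
Both $\ell_\theta$ and $r_\theta$ change the sign of $J_\theta$. Thus $\langle J_\theta,\Phi\rangle=\frac14\langle J_\theta,\nabla_\theta\Phi\rangle$. By Lemma~\ref{lem:gradient}(ii) and Claim~\ref{claim:second},
\[
|\Psi'(s)|\ll n\Bigl(\frac{e^{-cs}}{sn}\Bigr)^{1/2}\Bigl(\frac{\eta}{t^2n}\Bigr)^{1/2}=\frac{e^{-cs/2}}{s^{1/2}}\cdot\frac{\eta^{1/2}}t.
\]
Since $P_sf\to\E f$ as $s\to\infty$, integrating over $(0,\infty)$ gives \eqref{eq:decouple}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hamming}]
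Let $I(y)=\E_x\prod_jf_j(xa_jy)$ and $M=\prod_j\E f_j$. Lemma~\ref{lem:smooth} and Proposition~\ref{prop:smoothmix}, with $t=\eta^{1/4}$, give $\E I=M+O(\eta^c)$. Next,
\[
\E I^2=\E_{h\in A_n}\E_{x,y}\prod_jf_j(xa_jy)f_j(xha_jy).
\]
For all $i$ and $j$, the permutations $a_i$ and $ha_j$ agree at one point on average. Apply the estimate just proved to the $2k$ elements $a_j,ha_j$, and use Jensen's inequality in $h$. This gives $\E I^2=M^2+O(\eta^c)$. Hence $\E(I-M)^2\ll\eta^c$.
\end{proof}

\section{The Mixing Property of Classical Groups}\label{sec:classical}

\begin{theorem}\label{thm:classical}
For every $k$ there is $n_0$ such that every classical group $G$ of dimension $n\ge n_0$ over $\F_q$ satisfies
\[
\Lambda_k(G)\ll\min\{q^{-c},e^{-cn}\}.
\]
\end{theorem}

We first construct towers, after which the decay in $n$ will follow from Theorem~\ref{thm:tower}. For the decay in $q$ we repeat the merging of directions on a single coordinate, with the size of the field taking over the role of the exponent $m$.

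\subsection{Towers for a random element}

\begin{lemma}\label{lem:lineartower}
Let $n$ be large. For all but a proportion $q^{-2n/5}$ of the $g\in G$, the tuple $(1,g,\dots,g^{k-1})$ has a linear tower of width at least $cn$. In this tower, $\operatorname{s}(b)$ is at least the number of nontrivial cycles of $b$, for every $b\in\Alt(\Omega)$.
\end{lemma}

\begin{proof}
Let $V$ be the natural module, which is defined over $\F_{q^2}$ in the unitary case. Let $\langle\cdot,\cdot\rangle$ be its form, linear in the first variable, and zero in the case of $\SL_n$. Let $\mathsf Q(v)$ be the quadratic form in the orthogonal case, $\langle v,v\rangle$ in the unitary case, and $0$ otherwise. The group $G$ is normal in the full isometry group, with abelian quotient of order at most $q^2$. Put $M=\lfloor n/200\rfloor$.

Fix $v\ne0$ and reveal the vectors $v_i=g^iv$ one at a time. Suppose that $v_0,\dots,v_i$ are independent, where $i<4M$. Then $v_{i+1}$ is uniform on a set of the same size as the orbit of $v_i$ under the pointwise stabilizer of $v_0,\dots,v_{i-1}$ in $G$. By Witt's theorem, the corresponding orbit of the full isometry group consists of the vectors $u$ outside the span of $v_0,\dots,v_{i-1}$ such that
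\[
\mathsf Q(u)=\mathsf Q(v_i),\qquad\langle u,v_l\rangle=\langle v_i,v_l\rangle\quad(l<i).
\]
Over $\F_q$, the degrees of these equations sum to at most $8M$. By Warning's theorem, the orbit in $G$ has size at least $q^{n-8M-3}$. The span of $v_0,\dots,v_i$ has size at most $q^{8M}$. So $v_0,\dots,v_{4M}$ are dependent with probability at most $4Mq^{16M+3-n}\le q^{-4n/5}$.

By Markov's inequality, after discarding a proportion at most $q^{-2n/5}$ of the $g$, this dependence occurs for a proportion at most $q^{-2n/5}$ of the nonzero $v$. Fix a remaining $g$. By Warning's theorem again, a proportion at least $q^{-16M-2}$ of all $v$ satisfy $\mathsf Q(v)=0$ and $\langle v,g^lv\rangle=0$ for $1\le l\le4M$. Choose a solution for which $v_0,\dots,v_{4M}$ are independent, and put $u=g^{2M}v$. The vectors $g^lu$, $|l|\le2M$, are independent and span a totally singular subspace.

Suppose that $G\ne\SL_n(q)$. Choose $u'$ such that $\langle g^lu,u'\rangle=\delta_{l0}$ for $|l|\le2M$, and put $u^*=u'+\sum_{l=0}^M\xi_lg^lu$. Then
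\[
\langle u^*,g^lu^*\rangle=\langle u',g^lu'\rangle+\xi_l\qquad(1\le l\le M).
\]
Moreover, $\mathsf Q(u^*)-\mathsf Q(u')$ equals $\xi_0$ in the orthogonal case and $\xi_0+\xi_0^q$ in the unitary case. So we can choose the $\xi_l$ to make $\mathsf Q(u^*)$ and all these inner products vanish. The pairs $(g^iu,g^iu^*)$, $0\le i\le M$, are then mutually orthogonal hyperbolic pairs.

Let $\SL_{M+1}(q)$ act naturally on the span of the $g^iu$, dually on the span of the $g^iu^*$, and trivially on the orthogonal complement of both. This group is perfect, so it lies in $G$. If a matrix involves only indices up to $M-j$, then conjugation by $g^j$ shifts its indices by $j$. Take for $S$ the multiples of $k$ in $[0,M-k+1]$, and identify $(i,j)\in\Omega$ with $i+j$. This is the required linear tower.

For $G=\SL_n(q)$, take instead a functional $u^*$ with $u^*(g^lu)=\delta_{l0}$ for $|l|\le2M$. Use the common kernel of the functionals $u^*\circ g^{-i}$, $0\le i\le M$, as the complement.

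Finally, for $b\in\Alt(\Omega)$ the rank of $b-1$ is at least the number of nontrivial cycles of $b$. It is at most $2(M+1)<n/2$, so it equals $\operatorname{s}(b)$.
\end{proof}

\subsection{Large fields}
Boldface letters denote linear algebraic groups defined over $\F_q$, and ordinary letters denote their groups of $\F_q$-points. A variety has \emph{bounded complexity} if it is cut out of an affine space of dimension $O(1)$ by $O(1)$ equations of degree $O(1)$.

\begin{lemma}\label{lem:angle}
Let $\mathbf H$ be generated by closed connected subgroups $\mathbf H_0$ and $\mathbf H_1$, all three groups being of bounded complexity. If $H$ is $(q-1)/2$-quasirandom, then
\[
\|\pi_{H_0}\pi_{H_1}-\pi_H\|\ll q^{-c}
\]
in every unitary representation of $H$.
\end{lemma}

\begin{proof}
Let $d=\dim\mathbf H$ and $\mathbf V=(\mathbf H_0\times\mathbf H_1)^d$. The closures of the sets $(\mathbf H_0\mathbf H_1)^l$ are irreducible and increase strictly until they reach $\mathbf H$. So the product map $\mathbf V\to\mathbf H$ is dominant. The points at which its fiber has local dimension greater than $\dim\mathbf V-d$ form a proper closed subvariety of bounded complexity.

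By the Lang--Weil estimates, this subvariety contains a proportion $O(1/q)$ of the $\F_q$-points of $\mathbf V$. Outside it, each fiber has $O(q^{\dim\mathbf V-d})$ such points. Hence $(\pi_{H_0}\pi_{H_1})^d$ is the sum of a measure of mass $O(1/q)$ and a measure bounded by $O(1)\pi_H$. By Plancherel's formula and quasirandomness, the latter has norm $O(q^{-1/2})$ in each nontrivial irreducible representation. In such a representation,
\[
\|\pi_{H_0}\pi_{H_1}\|^{2d}=\|(\pi_{H_0}\pi_{H_1})^d\pi_{H_0}\|\ll q^{-1/2}.\qedhere
\]
\end{proof}

We return to the notation of Subsection~\ref{sub:skew}, with $|X|\le8^k$, and we regard permutations as matrices. The space $\F_q^X$ is a free module with basis $R$ over the commutative algebra $\F_q[\alpha]$. Let $Z_\alpha=\SL_{|R|}(\F_q[\alpha])$. This is a subgroup of $\SL(X)$ which centralizes $\alpha$. It contains $\SL(R)$, and it contains $\alpha$ because $\alpha^{|R|}=1$.

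\begin{lemma}\label{lem:linearskew}
\begin{enumerate}
\item[(i)] If $t=\beta$, or if $t$ is a noncentral element of $\SL(X_2)$, then $\rho_{Z_\alpha}(t)\ll q^{-c}$.
\item[(ii)] For every bounded $\psi$ on $\SL(X)$,
\[
\E_{u,v\in\SL(X)}\prod_{p\in[\alpha,\beta]}\psi(upv^{-1})=(\E\psi)^4+O(q^{-c}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The algebraic groups below are given by constructions independent of $q$ in bounded dimension, and so they have bounded complexity.

(i) Let $\mathbf Z=\SL_{|R|}(\overline\F_q[\alpha])$. Both $\mathbf Z$ and $Z_\alpha$ are generated by their elementary matrices. In particular, $\mathbf Z$ is connected. The commutator of $1+E_{il}$ and $1+\xi E_{lj}$ is $1+\xi E_{ij}$. So the two groups are the normal closures of $\SL_{|R|}(\overline\F_q)$ and of $\SL(R)$, respectively. Consequently $K(t,\mathbf Z)=\mathbf Z$, and $Z_\alpha$ is $(q-1)/2$-quasirandom by Theorem~\ref{thm:chars}(iii).

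It follows that $\{(v,v)\}$ and $\{(tvt^{-1},v)\}$ generate $\mathbf Z^2$, and Lemma~\ref{lem:angle} applies to them. Let $Z_\alpha^2$ act on the endomorphisms of an irreducible representation with character $\chi\ne1$. The two subgroups fix the identity and the image of $t$, respectively. The normalized inner product of these vectors has modulus $|\chi(t)|/\chi(1)$. This proves (i).

(ii) The centralizer of $\gamma$ in $\GL_{|X|}(\overline\F_q)$ is the unit group of an algebra, and hence is connected. Let $\mathbf D(\gamma)$ be its derived group, and define $\mathbf D(\gamma')$ likewise. Define $\mathbf H_0,\mathbf H_1$ from these connected groups as in \eqref{eq:H}, and let $\mathbf H$ be the group they generate. By Lemma~\ref{lem:generate}, $\mathbf H$ contains $\Alt(X)^2$.

Each projection of $\mathbf H$ contains $\Alt(X)$ and $\mathbf D(\gamma)$. The latter contains a copy of $\SL_{|X|/2}(\overline\F_q)$ acting in the same way on two halves of $X$ exchanged by $\gamma$. So each projection contains $1+\xi(E_{12}+E_{34})$ for every $\xi$ and every choice of four distinct indices. The commutator of this matrix with $1+E_{25}+E_{67}$ is $1+\xi E_{15}$. Hence both projections equal $\SL_{|X|}(\overline\F_q)$. The intersection of $\mathbf H$ with either factor is then normal in that factor and contains $\Alt(X)$. Thus $\mathbf H=\SL_{|X|}(\overline\F_q)^2$.

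The functions $\psi(uv^{-1})\psi(u\gamma v^{-1})$ and $\psi(u\alpha v^{-1})\psi(u\beta v^{-1})$ of $(u,v)$ are invariant under right multiplication by $H_0$ and $H_1$, respectively. By Lemma~\ref{lem:angle}, their covariance is $O(q^{-c})$. By Theorem~\ref{thm:chars}(i), each has mean $(\E\psi)^2+O(q^{-1/2})$.
\end{proof}

\begin{proposition}\label{prop:largeq}
Suppose that $(a_j)$ has a linear tower of width $8^k$ in a classical group $G$ over $\F_q$. If $w$ and the $f_j$ are bounded and $\E f_0=0$, then
\[
\Bigl|\E_{x,y}\,w(y)\prod_jf_j(xa_jy)\Bigr|\ll q^{-c}.
\]
\end{proposition}

\begin{proof}
Write $U=U_{f_0}$. For a cube $Q$ and a subgroup $Z\le G$ centralizing it, put
\[
\psi_{x,y}(z)=\prod_{p\in Q}f_0(xzpy),\qquad W(Q,Z)=\E_{x,y}\bigl(\E_{z\in Z}\psi_{x,y}(z)\bigr)^2.
\]
By Jensen's inequality, $W(Q,Z)$ does not increase when $Z$ is enlarged. For $s\in Z$, substituting $(xu,v^{-1}y)$ for $(x,y)$ gives
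\begin{equation}\label{eq:W}
\begin{split}
U([Q,s])&=\E_{x,y}\E_{u,v\in Z}\,\psi_{x,y}(uv^{-1})\psi_{x,y}(usv^{-1})\\
&=W(Q,Z)+O(\rho_Z(s)).
\end{split}
\end{equation}

Identify $S$ with $P_0\times\dots\times P_{k-1}$, where $|P_j|=8$. Apply Lemma~\ref{lem:cube} with $E_j=\SL(P_j)$ acting on the corresponding tensor factor of $\F_q^S$. With probability $1-O(1/q)$, none of the $h_j$ is central in $E_j$. It suffices to bound $U([s_0,\dots,s_{k-1}])$ from above for such $h_j$.

For $j\ge1$, the group $E_j^{(0)}\times E_j^{(j)}$ contains $s_j$ and centralizes the other directions. Use \eqref{eq:W} for this group and then for its subgroup $E_j^{(0)}$. By Theorem~\ref{thm:chars}(i), replacing $s_j$ by $h_j^{(0)}$ decreases $U$ by at most $O(q^{-1/2})$. We do this for each $j$ in turn, and work on level $0$ from now on.

Suppose that we have reached a cube $[Q,s,t]$, where $s\in\SL(X_1)$ and $t\in\SL(X_2)$ are noncentral and $\SL(X)$ centralizes $Q$. By \eqref{eq:W}, first for $\SL(X_1)$ and then for $Z_\alpha$,
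\[
U([Q,s,t])=U([Q,\alpha,t])+O(q^{-c})=U([Q,\alpha,\beta])+O(q^{-c}).
\]
The second equality uses Lemma~\ref{lem:linearskew}(i). Now apply Lemma~\ref{lem:linearskew}(ii) to each $\psi_{x,y}$, bound the fourth power by the square, and use \eqref{eq:W} once more. For any noncentral $z\in\SL(X)$, we obtain
\[
U([Q,\alpha,\beta])\le W(Q,\SL(X))+O(q^{-c})=U([Q,z])+O(q^{-c}).
\]
After merging all the factors $P_j$ in this way, we are left with one direction $z$, which is not central in $G$. Since $\E f_0=0$, we have $U([z])=\langle f_0,T_zf_0\rangle\le\rho_G(z)\ll q^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
Replace $f_0,f_1,\dots$ successively by their means. After translating $x$ by a power of $g$ and appending constant functions, each error term is a bounded multiple of a progression average whose first function has mean zero. So by \eqref{eq:conj} it suffices to bound
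\[
\E_g\sup_w\ \E_{x,y}\,w(y)\prod_jf_j(xg^jy)
\]
when $\E f_0=0$, the supremum being over bounded $w$.

The exceptional elements of Lemma~\ref{lem:lineartower} contribute at most $q^{-2n/5}$. Every other $g$ has a linear tower of width at least $cn$, which is at least $8^k$ when $n_0$ is large. For such $g$, Proposition~\ref{prop:largeq} gives the bound $O(q^{-c})$. Moreover, every $b$ occurring in Theorem~\ref{thm:tower} has $\operatorname{s}(b)\ge cn$. By Theorem~\ref{thm:chars}(ii) and (iii), $\|T_bf_0\|_2\le e^{-cn}$. So Theorem~\ref{thm:tower} gives the bound $O(e^{-cn})$.
\end{proof}

\section{Progressions in Finite Simple Groups}\label{sec:final}

We close with two consequences. Pulling back functions shows that $\Lambda_k$ does not increase on passing to a quotient group. By the classification of finite simple groups, Corollary~\ref{cor:alt} and Theorem~\ref{thm:classical} therefore give the following.

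\begin{corollary}
For every $k$ there is $r$ such that the family of all nonabelian finite simple groups, other than those of Lie type and rank less than $r$, has the mixing property for progressions of length $k$. In particular, for $G$ in this family and arbitrary $B_0,\dots,B_{k-1}\subseteq G$,
\[
\frac{|\{(x,g)\in G^2:xg^j\in B_j\text{ for all }j\}|}{|G|^2}=\prod_{j=0}^{k-1}\frac{|B_j|}{|G|}+o(1)
\]
as $|G|\to\infty$, uniformly in the sets $B_j$.
\end{corollary}

In alternating groups, the powers of $g$ can be replaced by arbitrary words. A fixed nontrivial word in independent uniform elements of $S_n$ has a bounded expected number of fixed points \cite{Nica}. The same then holds in $A_n$, and the proof of Corollary~\ref{cor:alt} applies without change.

\begin{corollary}
Let $w_0,\dots,w_{k-1}$ be distinct elements of the free group of rank $l$. Then for all bounded $f_0,\dots,f_{k-1}$ on $A_n$,
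\[
\E_{g_1,\dots,g_l}\Bigl|\E_x\prod_jf_j\bigl(xw_j(g_1,\dots,g_l)\bigr)-\prod_j\E f_j\Bigr|\le Cn^{-c},
\]
where $c>0$ depends only on $k$, and $C$ depends only on the words.
\end{corollary}

\end{document}
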